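\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{eg}[equation]{Example}
\newtheorem{para}[equation]{}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\qform}[1]{\langle #1\rangle}
\newcommand{\pform}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\ot}{\otimes}
\newcommand{\kx}{k^\times}
\newcommand{\ksq}{k^\times/k^{\times2}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\rkill}{\mathrm{redKill}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PSO}{PSO}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Spin}{Spin}
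\DeclareMathOperator{\hspin}{HSpin}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cores}{cor}

\begin{document}

\title{Five-fold Pfister forms and the Killing form of $E_8$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20G15 (11E04, 11E72, 17B25)}

\begin{abstract}
Over any field of characteristic $\ne2$, we attach a $5$-fold Pfister form to each group of type $E_8$ whose Rost invariant has odd order. This form classifies the group up to odd-degree extensions and determines its Killing form over the base field. Garibaldi's conditional theorem placing these Killing forms in $I^8$ thereby becomes an unconditional, exact formula. It also follows that Semenov's invariant of degree $5$ is always a symbol.
\end{abstract}

\maketitle

Part 1 of this paper (\S\S\ref{G.sec}--\ref{ker.sec}) concerns groups of type $E_8$ that are split by a quadratic extension. The subgroup $\SL_9/\mu_3$ lets us parametrize them by hermitian forms of rank 9. Their Rost invariant is then the Arason invariant of a 20-dimensional quadratic form. When it vanishes, a theorem of Hoffmann reduces the number of parameters to five.

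In Part 2 (\S\S\ref{slots.sec}--\ref{kill.sec}) we view these five parameters as the slots of a Pfister form $\phi$. We show that the group depends only on $\phi$, so that it can be called $E_8(\phi)$, and that conversely it determines $\phi$; see Th.~\ref{bij}. The key step is a residue computation over the affine line.

Part 3 (\S\S\ref{deg.sec}--\ref{cons.sec}) contains the main result, Th.~\ref{main}. \emph{If $G$ is any group of type $E_8$ whose Rost invariant has odd order, then there is a unique $5$-Pfister form $\phi_G$ over the base field such that $G$ and $E_8(\phi_G)$ become isomorphic over an extension of odd degree. Over the base field, the reduced Killing form of $G$ is
\[
\rkill_G\cong\qform{-1}\ot8\phi_G',
\]
where $\phi'_G$ is the $31$-dimensional pure part of $\phi_G$.} In particular, $\rkill_{E_8}-\rkill_G$ is Witt-equivalent to the 8-Pfister form $8\phi_G$.

Garibaldi \cite[Th.~16.2]{Ga} proved that this difference lies in $I^8$, assuming that the characteristic is not 2 or 3 and that a hypothesis on involutions of degree 16 holds. That hypothesis is an odd-degree version of the assertion that $e_3$ detects complete decomposability, an assertion since disproved by Qu\'eguiner-Mathieu and Tignol \cite{QT}. We make no use of it. In characteristic zero, Semenov \cite{Sem} used motivic cohomology to construct a class $u(G)\in H^5(k,\Z/2\Z)$ that vanishes exactly when $G$ splits over an odd-degree extension. Garibaldi and Semenov \cite{GS} computed $u(G)$ for the groups that come from Tits's construction or from $\Spin_{16}$, and for the former they related it to the Killing form. That $u(G)$ should always be a symbol is a case of a general conjecture on binary motives, see \cite[\S4]{Sem} and \cite[\S3]{GHZ}; as far as we know, this case was open. We prove that $u(G)=e_5(\phi_G)$. Hence $u$ is a symbol, it extends to all characteristics $\ne2$, and up to odd-degree extensions it detects isomorphism as well as splitting.

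\tableofcontents

\subsection*{Notation and conventions}
All fields have characteristic $\ne2$. We write $E_8$ for the split group of that type over a field $k$. It is its own automorphism group, so $H^1(k,E_8)$ classifies the groups $G$ of type $E_8$, and each of them has a Rost invariant $r(G)$, see \cite{GMS}. The zero class counts as having odd order. We use the following fact \cite[Prop.~12.1(1)]{Ga}:
\begin{equation}\label{iso}
\text{\emph{If $G$ is isotropic and $r(G)=0$, then $G$ is split.}}
\end{equation}

For quadratic forms we refer to \cite{Lam}. We put $\pform{a}=\qform{1,-a}$, and $nq$ denotes the orthogonal sum of $n$ copies of $q$. The pure part $\phi'$ of a Pfister form $\phi$ is defined by $\phi=\qform{1}\perp\phi'$. The map $e_n$ is the isomorphism $I^nk/I^{n+1}k\to H^n(k,\Z/2\Z)$ of \cite{OVV}. By Springer's theorem, forms that become isometric over an extension of odd degree are isometric.

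\part{Groups split by a quadratic extension}

\section{The groups $G(c,t)$}\label{G.sec}

The description in this section goes back to Weisfeiler \cite{We}. Chernousov has applied it to the Rost invariant of other exceptional groups \cite{Ch03} and to the invariant $f_5$ of $F_4$ \cite{Ch10}. We prove it in the form needed later.

\begin{para}\label{setup}
Fix a split maximal torus $T$ of $E_8$ and a Borel subgroup $TU$ with unipotent radical $U$. Write $W$ for the Weyl group and $\Lambda$ for the root lattice, normalized so that $(\alpha,\alpha)=2$ for roots $\alpha$. Then $\Lambda$ is both the character and the cocharacter lattice of $T$.

Choose a Chevalley basis with $[X_\alpha,X_{-\alpha}]=H_\alpha$ such that $X_\alpha\mapsto-X_{-\alpha}$ extends to an automorphism. This automorphism is conjugation by an element $\omega\in E_8(k)$ of order 2, which inverts $T$ and exchanges $U$ with its opposite. If $\Delta$ is a base of a closed subsystem of roots, then the $X_\delta$ for $\delta\in\Delta$ pin the corresponding subgroup, and $\omega$ acts on that subgroup by $x_{\pm\delta}(a)\mapsto x_{\mp\delta}(-a)$. For a subsystem of type $A_{n-1}$ we obtain a homomorphism $\SL_n\to E_8$ under which $\omega$ corresponds to the inverse transpose $g\mapsto g^{-\top}$.
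\end{para}

\begin{defn}\label{Gct}
Let $A$ be the elementary abelian group generated by $\omega$ and the 2-torsion of $T$. Then $H^1(k,A)=\ksq\times T(k)/T(k)^2$. For $c\in\kx$ and $t\in T(k)$, we write $G(c,t)$ for $E_8$ twisted by $(c,t)\in H^1(k,A)$.
\end{defn}

The construction commutes with extension of scalars. If $c$ is a square, then $G(c,t)$ is split, because $H^1(k,T)$ is trivial. Otherwise we put $K=k(\sqrt c)$ and write $\iota$ for its nontrivial $k$-automorphism. We identify a cocycle of $K/k$ with its value $z$ at $\iota$, so that $z\,\iota(z)=1$. With this convention, \emph{$G(c,t)$ is given by the cocycle $t\omega$}. Indeed, let $s\in T(k_{\mathrm{sep}})$ satisfy $s^2=t$, and let $\chi$ be the character of $K/k$ with values in $\Z/2\Z$. The pair $(c,t)$ is represented by $z_\sigma=s^{-1}\sigma(s)\omega^{\chi(\sigma)}$, and $sz_\sigma\sigma(s)^{-1}=(t\omega)^{\chi(\sigma)}$.

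\begin{lem}\label{weyl}
For every $w\in W$, we have $G(c,t)\cong G(c,wt)$.
\end{lem}

\begin{proof}
The matrix $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ is its own inverse transpose. So by \ref{setup}, each reflection in $W$ has a representative in $E_8(k)$ that commutes with $\omega$. Conjugate the cocycle by these representatives.
\end{proof}

The big cell $\Omega=UT\omega U$ is open in $E_8$, and $(u,t,u')\mapsto ut\omega u'$ is an isomorphism of varieties $U\times T\times U\to\Omega$.

\begin{lem}\label{cell}
Let $K=k(\sqrt c)$ be a quadratic field extension.
\begin{enumerate}
\item If $z=ut\omega u'\in\Omega(K)$ is a cocycle, then $t$ lies in $T(k)$ and $z$ is cohomologous to $t\omega$.
\item Every group of type $E_8$ that is split by $K$ is isomorphic to some $G(c,t)$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $(t\omega)^2=1$, the equation $\iota(z)=z^{-1}$ reads
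\[
\iota(u)\,\iota(t)\omega\,\iota(u')=u'^{-1}\,t\omega\,u^{-1}.
\]
By uniqueness of the decomposition, $\iota(t)=t$ and $u'=\iota(u)^{-1}$. This proves (1).

Over a finite field every group of type $E_8$ is split, so for (2) we may assume that $k$ is infinite. Let the group be given by a cocycle $z\in E_8(K)$. The condition $g^{-1}z\,\iota(g)\in\Omega$ defines an open subset of the Weil restriction $R_{K/k}(E_8)$. Over an algebraic closure this subset consists of the pairs $(g_1,g_2)$ with $g_1^{-1}zg_2\in\Omega$, because $\Omega^{-1}=\Omega$. So it is not empty. As $R_{K/k}(E_8)$ is a rational variety, the subset has a $k$-point, and (1) applies.
\end{proof}

\section{$\SL_9/\mu_3\subset E_8$}\label{A8.sec}

\begin{para}\label{coords}
Let $\epsilon_1,\dots,\epsilon_9$ be vectors with sum zero and $(\epsilon_i,\epsilon_j)=\delta_{ij}-\frac19$. The roots of $E_8$ can be realized as the vectors
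\[
\epsilon_i-\epsilon_j\quad\text{and}\quad\pm(\epsilon_i+\epsilon_j+\epsilon_l)\qquad(i,j,l\text{ distinct}).
\]
Those of the first kind form a subsystem of type $A_8$, and \ref{setup} gives a homomorphism $\SL_9\to E_8$ with kernel $\mu_3$. It sends coroots to coroots, so it has Rost multiplier 1. On the image of $\diag(d_1,\dots,d_9)$, the roots $\epsilon_i-\epsilon_j$ and $\epsilon_i+\epsilon_j+\epsilon_l$ take the values $d_i/d_j$ and $d_id_jd_l$.

The map on maximal tori is an isogeny of degree 3. It therefore identifies $T(k)/T(k)^2$ with the group of 9-tuples in $\ksq$ whose product is trivial. We write $t=(d_1,\dots,d_9)$ accordingly; representatives can always be chosen with $\prod d_i=1$. We put
\[
q(c,t):=\pform{c}\ot\qform{d_1,\dots,d_9,-1}.
\]
The second factor has trivial discriminant, so $q(c,t)$ is a 20-dimensional form in $I^3k$.
\end{para}

\begin{eg}[the split group]\label{split.eg}
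Let $t_0=(-1,-1,-1,-1,1,1,1,1,1)$. Then $q(c,t_0)$ is hyperbolic, and we claim that $G(c,t_0)$ is split. We may assume that $c$ is not a square. The eight roots
\[
\epsilon_i-\epsilon_{i+4},\qquad\epsilon_i+\epsilon_{i+4}+\epsilon_9\qquad(1\le i\le4)
\]
are pairwise orthogonal, so the corresponding copies of $\SL_2$ commute. Each of these roots takes the value $-1$ on $t_0$. Hence $t_0\omega$ acts on each copy by $g\mapsto Dg^{-\top}D^{-1}$ with $D=\diag(1,-1)$, and twists it into the special unitary group of a hyperbolic plane, which is split. Thus $G(c,t_0)$ contains a split torus of rank 8.
\end{eg}

\begin{prop}\label{herm}
For fixed $c$, the isomorphism class of $G(c,t)$ depends only on the Witt class of $q(c,t)$. Moreover, $r(G(c,t))=e_3(q(c,t))$.
\end{prop}

\begin{proof}
If $c$ is a square, the group is split and the form is hyperbolic. Otherwise, regard $t$ as the matrix $\diag(d_1,\dots,d_9)\in\SL_9(k)$, and let $h_t$ be the hermitian form over $K/k$ with this Gram matrix. Its trace form is $\pform{c}\ot\qform{d_1,\dots,d_9}$.

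Suppose that $q(c,t)$ and $q(c,\tilde t)$ are Witt-equivalent. Then $h_t$ and $h_{\tilde t}$ have isometric trace forms, so they are isometric by Jacobson's theorem \cite[10.1.1]{Sch}. That is, $\tilde t=g\,t\,\iota(g)^\top$ for some $g\in\GL_9(K)$. The determinant of $g$ has norm 1, so multiplying $g$ on the right by $\diag(\det g^{-1},1,\dots,1)$ preserves this equation and puts $g$ in $\SL_9(K)$. In $E_8(K)$ we then have $g\,(t\omega)\,\iota(g)^{-1}=\tilde t\omega$, which proves the first claim.

Twisting $\SL_9\to E_8$ by $t_0\omega$ gives a homomorphism $\SU(h_{t_0})\to G(c,t_0)$ of Rost multiplier 1, whose target is split by Example \ref{split.eg}. The cocycle $tt_0^{-1}$ of $\SU(h_{t_0})$ corresponds to the hermitian form $h_t$, and it twists $G(c,t_0)$ into $G(c,t)$. Hence $r(G(c,t))$ is the Rost invariant of this cocycle in $\SU(h_{t_0})$. By \cite[31.44]{KMRT}, that is $e_3$ of the difference of the trace forms of $h_t$ and $h_{t_0}$. The difference is Witt-equivalent to $q(c,t)$.
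\end{proof}

\section{The kernel of the Rost invariant}\label{ker.sec}

Hoffmann \cite{Ho} proved that \emph{an anisotropic form in $I^4k$ of dimension $<24$ has dimension $0$ or $16$}. A 16-dimensional form in $I^4k$ is similar to a Pfister form \cite[X.5.6]{Lam}.

\begin{defn}\label{phi.def}
Suppose that $r(G(c,t))=0$. By Prop.~\ref{herm}, the 20-dimensional form $q(c,t)$ lies in $I^4k$. It is therefore Witt-equivalent to $\qform{s}\psi$ for some $s\in\kx$ and some 4-Pfister form $\psi$, possibly hyperbolic. We define the 5-Pfister form
\[
\phi(c,t):=\psi\perp\qform{s}\psi.
\]
\end{defn}

Similar Pfister forms are isometric, so both summands are determined by the Witt class of $q(c,t)$. It follows that $\phi(c,t)$ is well defined and commutes with extension of scalars. Note that $\phi(c,t_0)$ is hyperbolic.

\begin{para}[Five parameters]\label{five}
Index the first eight coordinates by the vectors $v\in\F_2^3$. For $b=(b_0,b_1,b_2,b_3)\in(\kx)^4$, define $t(b)\in T(k)/T(k)^2$ by
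\[
d_v=b_0\,b_1^{v_1}b_2^{v_2}b_3^{v_3},\qquad d_9=1.
\]
The product of these nine elements is a square, as required. Put
\[
G(c;b):=G(c,t(b))\quad\text{and}\quad\psi(c;b):=\pform{c}\ot\qform{1,b_1}\ot\qform{1,b_2}\ot\qform{1,b_3}.
\]
Then $q(c,t(b))$ is Witt-equivalent to $\qform{b_0}\psi(c;b)$. So $G(c;b)$ has Rost invariant zero, and its 5-Pfister form is
\[
\phi(c;b):=\phi(c,t(b))=\pform{c}\ot\bigotimes_{i=0}^3\qform{1,b_i}.
\]
\end{para}

\begin{prop}\label{normal}
If $r(G(c,t))=0$, then there is a $b\in(\kx)^4$ such that $G(c,t)\cong G(c;b)$ and $\phi(c,t)\cong\phi(c;b)$.
\end{prop}

\begin{proof}
Take $s$ and $\psi$ as in Def.~\ref{phi.def}. The Pfister form $\psi$ is hyperbolic over $k(\sqrt c)$, so it can be written as $\pform{c}\ot\qform{1,b_1}\ot\qform{1,b_2}\ot\qform{1,b_3}$. With $b_0=s$, the forms $q(c,t)$ and $q(c,t(b))$ are Witt-equivalent. Now apply Prop.~\ref{herm}.
\end{proof}

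\part{Groups of type $E_8$ constructed from Pfister forms}

\section{Changing the slots}\label{slots.sec}

\begin{para}\label{mod2}
The space $\Lambda/2\Lambda$ carries the nondegenerate quadratic form $\nu(\lambda)=\frac12(\lambda,\lambda)\bmod2$. The 120 pairs of roots $\pm\alpha$ correspond bijectively to the vectors with $\nu=1$, and $W$ maps onto the orthogonal group of $\nu$ \cite[VI.4, Exercise 1]{Bou}.

For a subset $S\subset\{1,\dots,9\}$ of even size, let $\lambda_S\in\Lambda/2\Lambda$ be the class of $\sum_{i\in S}\pm\epsilon_i$, taken with equally many signs of each kind. The map $S\mapsto\lambda_S$ takes symmetric differences to sums and is bijective, and $\nu(\lambda_S)=|S|/2$. With the indexing of \ref{five}, let $\lambda_0$ correspond to $\F_2^3$, and let $\lambda_i$ correspond to $\{v\mid v_i=1\}$ for $i=1,2,3$. Viewing these as cocharacters modulo 2, we have
\[
t(b)=\prod_{i=0}^3\lambda_i(b_i)\quad\text{in }T(k)/T(k)^2.
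\]
The nonzero elements of the span $\Sigma$ of the $\lambda_i$ correspond to the supports of the nonzero affine functions on $\F_2^3$. These supports have size 4 or 8. Hence \emph{$\Sigma$ is totally singular of dimension $4$}, and $\Sigma^\perp=\Sigma$.
\end{para}

\begin{lem}\label{perm}
Permuting $b_0,b_1,b_2,b_3$ does not change $G(c;b)$.
\end{lem}

\begin{proof}
A permutation of the $\lambda_i$ defines an isometry of $\Sigma$. By Witt's extension theorem it extends to an isometry of $\nu$, so it is induced by an element of $W$. Apply Lemma \ref{weyl}.
\end{proof}

The proof of the next result adapts the chain equivalence argument of Elman and Lam \cite[\S X.1]{Lam} so as to leave the slot $c$ untouched.

\begin{prop}\label{slots}
If $\phi(c;b)\cong\phi(c;\tilde b)$, then $G(c;b)\cong G(c;\tilde b)$.
\end{prop}

\begin{proof}
For $I\subset\{0,1,2,3\}$, put $\beta_I=\bigotimes_{i\in I}\qform{1,b_i}$. The following moves change neither $\phi(c;b)$ nor $G(c;b)$:
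\begin{enumerate}
\item[(a)] permuting the $b_i$;
\item[(b)] multiplying $b_i$ by a nonzero value of $\pform{c}\beta_I$, where $i\notin I$;
\item[(c)] replacing $b_i,b_j$ by $b_i+b_j,\ b_ib_j$, where $i\ne j$ and $b_i+b_j\ne0$.
\end{enumerate}
For (a), this is Lemma \ref{perm}. Using (a), we may assume that $i=0$ in (b) and that $i,j\ge1$ in (c). Then both moves preserve $\psi(c;b)$ and $\qform{b_0}\psi(c;b)$; for (b), the reason is that nonzero values of a Pfister form are similarity factors. So Prop.~\ref{herm} applies.

Fix $0\le m\le n\le3$ and put $\tau=\pform{c}\beta_{\{0,\dots,m-1\}}$. We claim: \emph{if $e\in\kx$ is represented by $\tau\beta'_{\{m,\dots,n\}}$, then moves that alter only $b_m,\dots,b_n$ can achieve $b_m=e$.} For $n=m$, use (b). For $n>m$, put $I=\{m,\dots,n-1\}$ and write $e=x+b_ny$, where $x$ is a value of $\tau\beta_I'$ and $y$ is a value of $\tau\beta_I$. If $y\ne0$, replace $b_n$ with $b_ny$ by (b). If $x\ne0$, achieve $b_m=x$ by induction on $n$. Now $e$ equals $b_m$, $b_n$, or $b_m+b_n$, and (a) or (c) finishes the proof of the claim.

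Suppose that $b_i=\tilde b_i$ for all $i<m$. Cancelling $\tau$ from the isometry $\phi(c;b)\cong\phi(c;\tilde b)$ shows that $\tau\beta'_{\{m,\dots,3\}}$ represents $\tilde b_m$. By the claim we can achieve $b_m=\tilde b_m$ as well. After four such steps, $b=\tilde b$.
\end{proof}

\section{Residues}\label{res.sec}

The goal of this section is to show that the Pfister form of a split group is hyperbolic.

\begin{para}[$\hspin_{16}\subset E_8$]\label{D8}
Let $\theta=\lambda_0(-1)$ be the image of $\diag(-1,\dots,-1,1)$, and let $H$ be the identity component of its centralizer in $E_8$. The roots of $H$ are $\epsilon_i-\epsilon_j$ and $\pm(\epsilon_i+\epsilon_j+\epsilon_9)$ with $i,j\le8$. In terms of the orthonormal vectors $f_i=\epsilon_i+\frac12\epsilon_9$, they are the $\pm f_i\pm f_j$. So $H$ has type $D_8$. Its Weyl group contains $-1$, hence $H$ contains $\omega$ and all of $A$.
\end{para}

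\begin{lem}\label{D8.lem}
Suppose that $c$ is not a square. The image of $(c,t(b))$ under $H^1(k,A)\to H^1(k,H)\to H^1(k,\PSO_{16})$ is given by the involution adjoint to $\psi(c;b)$.
\end{lem}

\begin{proof}
Realize $\SO_{16}$ as the group of the form $\sum_{i=1}^8x_iy_i$, with the usual pinning, in which opposite root vectors are transposes of each other. By \ref{setup}, $\omega$ acts by the inverse transpose. On this group, that is conjugation by the matrix exchanging each $x_i$ with $y_i$.

Represent $t(b)$ by $\diag(d_1,\dots,d_8,m^2)\in\SL_9(k)$ with $m\in\kx$. The roots $f_i-f_j$ and $f_i+f_j$ take the values $d_i/d_j$ and $m^2d_id_j$ on it. Thus the image of $t(b)\omega$ in $\PSO_{16}$ lifts to the cocycle
\[
(x_i,y_i)\mapsto\bigl(md_i\,y_i,\ (md_i)^{-1}x_i\bigr)
\]
of $\SO_{16}$. The twisted Galois action fixes the vectors with $x_i=md_i\,\iota(y_i)$. On these the quadratic form is $\sum md_iN_{K/k}(y_i)$, which is $\qform{mb_0}\psi(c;b)$.
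\end{proof}

\begin{lem}\label{ram}
Let $c,b_1,b_2,b_3\in\kx$. If $G(c;\pi,b_1,b_2,b_3)$ is split over the Laurent series field $k((\pi))$, then $\psi=\pform{c}\ot\bigotimes_{i=1}^3\qform{1,b_i}$ is hyperbolic over $k$.
\end{lem}

\begin{proof}
We may assume that $c$ is not a square. Let $G_1$ be the $k$-group $G(c;1,b_1,b_2,b_3)$, and let $X_1$ be its variety of Borel subgroups. Since $A$ is abelian, $\theta$ is a $k$-point of $G_1$. The group in the statement is the twist of $G_1$ by the cocycle of $k((\sqrt\pi))/k((\pi))$ that sends the nontrivial automorphism $\sigma$ to $\theta$. A Borel subgroup of it is therefore a point $p\in X_1(k((\sqrt\pi)))$ with $\theta\cdot\sigma(p)=p$.

As $X_1$ is projective, $p$ extends to a point over $k[[\sqrt\pi]]$. The automorphism $\sigma$ acts trivially on the residue field, so the reduction of $p$ is a $k$-point of $X_1$ fixed by $\theta$. In other words, $\theta$ lies in a Borel $k$-subgroup $B$ of $G_1$. Because $\theta$ is semisimple, its connected centralizer in $B$ is a Borel $k$-subgroup of its connected centralizer in $G_1$. By Lemma \ref{D8.lem}, the latter group is isogenous to $\SO(\psi)$. So $\SO(\psi)$ is quasi-split, and the Pfister form $\psi$ is isotropic, hence hyperbolic.
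\end{proof}

\begin{thm}\label{crux}
If $G(c,t)$ is split, then $\phi(c,t)$ is hyperbolic.
\end{thm}

\begin{proof}
We may assume that $c$ is not a square.

\smallskip\noindent\emph{Step 1: a path from $t_0$ to $t$.}
By Example \ref{split.eg}, the cocycles $t_0\omega$ and $t\omega$ are both trivial in cohomology. So $t\omega=g^{-1}t_0\omega\,\iota(g)$ for some $g\in E_8(K)$. The group $E_8(K)$ is generated by root elements \cite{St}, say $g=\prod_jx_{\alpha_j}(a_j)$. For an indeterminate $y$, put
\[
g(y)=\prod_jx_{\alpha_j}(a_jy)\quad\text{and}\quad z(y)=g(y)^{-1}\,t_0\omega\,\iota(g(y))\ \in E_8(K[y]).
\]
Then $z(y)$ is a cocycle of $K(y)/k(y)$, with $z(0)=t_0\omega$ and $z(1)=t\omega$. These two values lie in $\Omega$. Hence $z(y)$ lies in $\Omega(K(y))$, and its $T$-component $t(y)$ is regular at $0$ and $1$, with $t(0)=t_0$ and $t(1)=t$. By Lemma \ref{cell}(1), $t(y)$ belongs to $T(k(y))$ and $G(c,t(y))$ is split. In particular, the form $\Phi:=\phi(c,t(y))$ over $k(y)$ is defined.

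\smallskip\noindent\emph{Step 2: $\Phi$ is unramified.}
Let $F$ be the completion of $k(y)$ at a closed point of the affine line. It is a Laurent series field over a coefficient field $k_1$. The element $c$ is a unit, so its square class in $F$ comes from $k_1$. By Prop.~\ref{normal}, there is a $b\in(F^\times)^4$ such that $G(c;b)$ is split and $\Phi_F\cong\phi(c;b)$.

If all the $b_i$ have even valuation, then the second residue of $\Phi_F$ is zero. Otherwise, use permutations, multiplication by squares, and the isometry $\qform{1,a}\qform{1,a'}\cong\qform{1,a}\qform{1,aa'}$ to arrange that $b_0$ is a uniformizer and $b_1,b_2,b_3\in k_1^\times$. The group $G(c;b)$ remains split, by Prop.~\ref{slots}. By Lemma \ref{ram}, $\psi(c;b)$ is hyperbolic, and therefore so is $\Phi_F$.

\smallskip\noindent\emph{Step 3: specialization.}
All second residues of $\Phi$ on the affine line vanish. By Milnor's exact sequence \cite[IX.3.1]{Lam}, the Witt class of $\Phi$ comes from some $\Phi_0\in W(k)$. Over $k((y))$, the element $t(y)$ equals $t_0$ up to a square, so $\Phi_0$ equals $\phi(c,t_0)=0$ there. Over $k((y-1))$, the same reasoning shows that $\Phi_0$ equals $\phi(c,t)$. Since $W(k)$ injects into the Witt rings of both fields, $\phi(c,t)=\Phi_0=0$ in $W(k)$.
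\end{proof}

\section{The groups $E_8(\phi)$}\label{bij.sec}

Every 5-Pfister form $\phi$ can be written as $\phi(c;b)$. We put $E_8(\phi):=G(c;b)$.

\begin{thm}\label{bij}
The group $E_8(\phi)$ depends only on the isometry class of $\phi$. The map $\phi\mapsto E_8(\phi)$ commutes with extension of scalars and gives a bijection
\[
\fbox{\parbox{1.3in}{\raggedright $5$-Pfister forms over $k$, up to isometry}}
\ \longrightarrow\
\fbox{\parbox{2.5in}{\raggedright groups $G$ of type $E_8$ over $k$ with $r(G)=0$ that are split by an extension of degree $\le2$, up to isomorphism}}
\]
The group $E_8(\phi)$ is split if $\phi$ is hyperbolic and anisotropic otherwise.
\end{thm}

\begin{proof}
If $\phi(c;b)$ is hyperbolic, then $G(c;b)\cong G(c;1,-1,1,1)$ by Prop.~\ref{slots}. This group is split by Prop.~\ref{herm} and Example \ref{split.eg}. Combining this with Th.~\ref{crux}, we find for every extension $F/k$:
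\begin{equation}\label{iff}
G(c;b)_F\text{ is split}\iff\phi(c;b)_F\text{ is hyperbolic}.
\end{equation}
Two 5-Pfister forms that become hyperbolic over the same extensions are isometric, by the subform theorem applied over their function fields \cite[\S X.4]{Lam}. Therefore
\begin{equation}\label{inj}
G(c;b)\cong G(\tilde c;\tilde b)\implies\phi(c;b)\cong\phi(\tilde c;\tilde b).
\end{equation}

Conversely, suppose that $\phi(c;b)\cong\phi(\tilde c;\tilde b)$. If $\tilde c$ is a square, then both groups are split by \eqref{iff}. If not, then \eqref{iff} shows that $k(\sqrt{\tilde c})$ splits $G(c;b)$. By Lemma \ref{cell}(2) and Prop.~\ref{normal}, we have $G(c;b)\cong G(\tilde c;b^*)$ for some $b^*$. Then $\phi(\tilde c;b^*)\cong\phi(\tilde c;\tilde b)$ by \eqref{inj}, and $G(\tilde c;b^*)\cong G(\tilde c;\tilde b)$ by Prop.~\ref{slots}.

The map is thus well defined, and it clearly commutes with extension of scalars. It is injective by \eqref{inj} and surjective by Lemma \ref{cell}(2) and Prop.~\ref{normal}. The last sentence follows from \eqref{iff} and \eqref{iso}.
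\end{proof}

\section{The Killing form of $E_8(\phi)$}\label{kill.sec}

As in \cite[\S13]{Ga}, the \emph{reduced Killing form} $\rkill$ is obtained by dividing the Killing form of the Chevalley Lie algebra over $\Z$ by 60, and then extending scalars and twisting. On the split Lie algebra it pairs $X_\alpha$ with $X_{-\alpha}$ to give 1, and it restricts to the form of the lattice $\Lambda$ on $\Lie(T)$. That restriction is $8\qform{1}$, because $\Lambda\ot\Z[\frac12]$ has an orthonormal basis. So $\rkill_{E_8}$ is Witt-equivalent to $8\qform{1}$.

\begin{prop}\label{kill}
We have
\[
\rkill_{G(c,t)}\cong8\qform{c}\perp\qform{-2}\pform{c}\ot\qform{\alpha(t)\mid\alpha>0}.
\]
For every $5$-Pfister form $\phi$, we have $\rkill_{E_8(\phi)}\cong\qform{-1}\ot8\phi'$.
\end{prop}

\begin{proof}
The first formula is clear if $c$ is a square. Otherwise, the Lie algebra of $G(c,t)$ is the fixed space of $t\omega\circ\iota$ on $\Lie(E_8)\ot K$. It is the orthogonal sum of $\sqrt c\,\Lie(T)$, which contributes $8\qform{c}$, and the planes
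\[
\{aX_\alpha-\alpha(t)^{-1}\iota(a)X_{-\alpha}\mid a\in K\}\qquad(\alpha>0).
\]
On such a plane the form is $-2\alpha(t)^{-1}N_{K/k}(a)$. This proves the first formula.

Now take $t=t(b)$. Up to squares, $\alpha(t)=\prod_ib_i^{(\alpha,\lambda_i)}$. The map $\lambda\mapsto((\lambda,\lambda_i))_i$ from $\Lambda/2\Lambda$ to $\F_2^4$ is surjective with kernel $\Sigma$, by \ref{mod2}. The form $\nu$ vanishes on $\Sigma$. On any other coset $\lambda+\Sigma$, it is the nonconstant affine function $\lambda+s\mapsto\nu(\lambda)+(\lambda,s)$, so it takes the value 1 exactly eight times. Therefore each nonzero vector of $\F_2^4$ comes from exactly eight positive roots, and the zero vector comes from none. That is,
\[
\qform{\alpha(t)\mid\alpha>0}\cong8\beta'\quad\text{for }\beta=\bigotimes_{i=0}^3\qform{1,b_i}.
\]
Since $\qform{2,2}\cong\qform{1,1}$, the reduced Killing form is $\qform{-1}\ot8\bigl(\qform{-c}\perp\pform{c}\beta'\bigr)$. The form in parentheses is the pure part of $\pform{c}\beta=\phi(c;b)$.
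\end{proof}

The first formula is the counterpart, in our parameters, of \cite[Th.~14.1]{Ga}. The division into 31 blocks of dimension 8 in the second one is modelled on Thompson's Dempwolff decomposition of the complex Lie algebra \cite{Th}.

\begin{eg}[real groups]
Let $k=\mathbb R$ and $c=-1$, and suppose that exactly $n$ of the $d_i$ are negative. Propositions \ref{herm} and \ref{kill} give the following table, in which forms are listed by their signatures.
\[
\begin{array}{|c|ccccc|}\hline
n&0&2&4&6&8\\\hline
q(c,t)&16&8&0&-8&-16\\
r(G(c,t))&0&\ne0&0&\ne0&0\\
\phi(c,t)&32&\text{undefined}&0&\text{undefined}&0\\
\rkill_{G(c,t)}&-248&-24&8&-24&8\\\hline
\end{array}
\]
Over $\mathbb Q$, the group $E_8(32\qform{1})$ is therefore compact at the real place. By Th.~\ref{bij}, it is split by a field $F$ exactly when $32\qform{1}$ is hyperbolic over $F$. This recovers Semenov's answer \cite{Sem} to a question of Serre, by a different method.
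\end{eg}

\part{Groups whose Rost invariant has odd order}

\section{Degrees of splitting fields}\label{deg.sec}

The computation of the $J$-invariant in this section is due to Petrov and Semenov, see \cite{PS} and \cite[\S8]{Sem}. We give a short proof that works in every characteristic $\ne2$.

\begin{para}\label{J}
Write $\Ch$ for the Chow ring modulo 2. The ring $\Ch$ of a split simply connected group is the quotient of the ring $\Ch$ of its variety of Borel subgroups by the ideal generated by $\Ch^1$. By \cite{Kac}, with subscripts indicating degrees,
\begin{align*}
\Ch(E_8)&=\F_2[x_3,x_5,x_9,x_{15}]/(x_3^8,x_5^4,x_9^2,x_{15}^2),\\
\Ch(E_7)&=\F_2[y_3,y_5,y_9]/(y_3^2,y_5^2,y_9^2).
\end{align*}
Let $G$ have type $E_8$, let $X$ be its variety of Borel subgroups, and let $R$ be the image of $\Ch(X)\to\Ch(X_{k_{\mathrm{sep}}})\to\Ch(E_8)$. The $J$-invariant $(j_1,j_2,j_3,j_4)$ of $G$ at the prime 2 is defined in \cite{PSZ}. We need three of its properties:
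\begin{itemize}
\item $j_i=0$ if the $i$-th generator of $\Ch(E_8)$ lies in $R$;
\item $j_4\le1$;
\item the 2-part of the greatest common divisor of the degrees of the finite splitting fields of $G$ is at most $2^{j_1+j_2+j_3+j_4}$ \cite[Prop.~6.6]{PSZ}.
\end{itemize}
\end{para}

\begin{prop}\label{quad}
If $r(G)$ has odd order, then there is a separable extension $L/k$ of odd degree such that $r(G_L)=0$ and $G_L$ is split by an extension of $L$ of degree $\le2$.
\end{prop}

\begin{proof}
The fixed field of a Sylow pro-2 subgroup of the absolute Galois group is a union of separable extensions of odd degree. It suffices to prove the assertion over this field, because the conclusion then holds over a finite subextension. So we assume that the degree of every finite separable extension of $k$ is a power of 2. One such extension splits $G$, hence $r(G)=0$.

Let $Y$ be the variety of parabolic subgroups of $G$ with Levi factor of semisimple type $E_7$. Over $k(Y)$ the group $G$ is isotropic, so it is split by \eqref{iso}. Thus the generic fiber $Z$ of $X\to Y$ is the variety of Borel subgroups of the split $E_7$, and its Chow ring does not change under field extensions. The restriction $\Ch(X)\to\Ch(Z)$ is surjective by localization, and it factors through $\Ch(X_{k_{\mathrm{sep}}})$. Dividing by the ideals generated by $\Ch^1$, we obtain a homomorphism of graded rings
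\[
\rho\colon\Ch(E_8)\to\Ch(E_7)\quad\text{with}\quad\rho(R)=\Ch(E_7).
\]
In degrees 3 and 5, the ring $\Ch(E_8)$ is spanned by $x_3$ and $x_5$ respectively, so both lie in $R$. In degree 9 it is spanned by $x_9$ and $x_3^3$, and $\rho(x_3^3)=y_3^3=0$. Hence $R$ contains $x_9$ or $x_9+x_3^3$, and in either case it contains $x_9$.

By \ref{J}, we have $j_1=j_2=j_3=0$, and $X$ has a closed point whose degree is not divisible by 4. On a smooth variety, the greatest common divisor of the degrees of the closed points is unchanged if one allows only separable residue fields \cite[Th.~9.2]{GLL}. So there is such a point with separable residue field. Its degree is a power of 2, hence is at most 2, and its residue field splits $G$.
\end{proof}

\section{The main theorem}\label{main.sec}

We will use a descent theorem of Rost \cite[Prop.~2]{Ro}: \emph{if an element of $I^nk/I^{n+1}k$ is represented by an $n$-Pfister form over an extension of odd degree, then it is represented by an $n$-Pfister form over $k$.} It plays the same role here as in Serre's definition of the invariant $f_5$ of Albert algebras.

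\begin{thm}\label{main}
Let $k$ be a field of characteristic $\ne2$, and let $G$ be a group of type $E_8$ over $k$ whose Rost invariant has odd order. There is a $5$-Pfister form $\phi_G$ over $k$, unique up to isometry, such that $G$ and $E_8(\phi_G)$ become isomorphic over an extension of odd degree. That extension can be chosen separable. Moreover:
\begin{enumerate}
\item For every extension $F/k$, we have $\phi_{G_F}\cong(\phi_G)_F$. This form is hyperbolic if and only if $G_F$ is split by an odd-degree extension of $F$.
\item Two such groups $G$ and $\tilde G$ become isomorphic over an odd-degree extension of $k$ if and only if $\phi_G\cong\phi_{\tilde G}$. Every $5$-Pfister form occurs.
\item Over $k$, we have $\rkill_G\cong\qform{-1}\ot8\phi_G'$. Consequently,
\[
\rkill_{E_8}-\rkill_G=8\phi_G\quad\in I^8k.
\]
\end{enumerate}
\end{thm}

\begin{proof}
By Prop.~\ref{quad} and Th.~\ref{bij}, there are a separable extension $L/k$ of odd degree and a 5-Pfister form $\phi$ over $L$ with $G_L\cong E_8(\phi)$. We show that $\phi$ descends to $k$.

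Write $L\ot_kL$ as a product of fields $M_j$, each equipped with two $k$-embeddings $p_1,p_2\colon L\to M_j$. Both $E_8(p_1\phi)$ and $E_8(p_2\phi)$ are isomorphic to $G_{M_j}$, so $p_1\phi\cong p_2\phi$ by Th.~\ref{bij}. Put $\xi=\cores_{L/k}e_5(\phi)$, and view $M_j$ as an extension of $L$ via $p_1$. The double coset formula gives
\[
\res_{L/k}\xi=\sum_j\cores_{M_j/L}e_5(p_2\phi)=\sum_j\cores_{M_j/L}e_5(p_1\phi)=[L:k]\,e_5(\phi)=e_5(\phi).
\]
By Rost's theorem, $\xi=e_5(\phi_G)$ for some 5-Pfister form $\phi_G$ over $k$. The Pfister forms $(\phi_G)_L$ and $\phi$ are congruent modulo $I^6L$, so they are isometric by the Arason--Pfister Hauptsatz. Hence $G_L\cong E_8(\phi_G)_L$.

Any two extensions of odd degree embed in a third one. Uniqueness and (2) therefore follow from Th.~\ref{bij} and Springer's theorem. For (1), note that one of the factors of $L\ot_kF$ has odd degree over $F$, and that $G$ and $E_8(\phi_G)$ are isomorphic over it. So $\phi_{G_F}\cong(\phi_G)_F$ by uniqueness. The rest of (1) is (2) applied over $F$, with $\tilde G$ split.

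The two forms in the first assertion of (3) are defined over $k$, and they are isometric over $L$ by Prop.~\ref{kill}. They are isometric over $k$ by Springer's theorem. Finally, $\rkill_{E_8}-\rkill_G=8\qform{1}+8\phi_G'=8\phi_G$ in the Witt ring.
\end{proof}

\begin{rmk}
If $-1$ is a sum of four squares in $k$, for instance in positive characteristic, then $8=0$ in $W(k)$. In that case all the groups in the theorem have the same reduced Killing form, although $\phi_G$ can be anisotropic.
\end{rmk}

\begin{rmk}
We do not know whether $G$ is isomorphic to $E_8(\phi_G)$ over $k$ itself whenever $r(G)=0$. By Th.~\ref{bij}, it is if $G$ is split by a quadratic extension. A positive answer in general would imply Serre's Conjecture II for $E_8$ in characteristic $\ne2$.
\end{rmk}

\section{Consequences}\label{cons.sec}

Throughout this section, $G$ is a group of type $E_8$ whose Rost invariant has odd order. In characteristic zero, Semenov's invariant $u(G)\in H^5(k,\Z/2\Z)$ has the following property \cite[Th.~8.7]{Sem}: for every extension $F/k$, it vanishes over $F$ if and only if $G_F$ is split by an odd-degree extension of $F$.

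\begin{cor}\label{symbol}
In characteristic zero, $u(G)=e_5(\phi_G)$. In particular, $u(G)$ is a symbol.
\end{cor}

\begin{proof}
By Th.~\ref{main}(1), the classes $u(G)$ and $e_5(\phi_G)$ vanish over the same extensions of $k$. We may assume that both are nonzero. The function field of $\phi_G$ kills $u(G)$, and the only nonzero class of degree 5 killed by that field is $e_5(\phi_G)$ \cite[Th.~2.1]{OVV}.
\end{proof}

\begin{cor}
If $\phi_G$ is anisotropic, then the upper motive with coefficients in $\F_2$ of the variety of Borel subgroups of $G$ is the Rost motive of $\phi_G$.
\end{cor}

\begin{proof}
By Th.~\ref{main}(1), this variety and the quadric of $\phi_G$ each have a zero-cycle of odd degree over the function field of the other. So their upper motives are isomorphic \cite[Cor.~2.15]{Kar}.
\end{proof}

Garibaldi's construction \cite[\S11]{Ga} is the map on Galois cohomology induced by inclusions $\PGL_2^{\times4}\times\mu_2\subset\hspin_{16}\subset E_8$, where $\mu_2$ is the center of $\hspin_{16}$. Its input consists of four quaternion algebras and a square class. The next result was obtained in the proof of \cite[Th.~16.2]{Ga} under the hypothesis mentioned in the introduction.

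\begin{cor}
Every group $E_8(\phi)$ arises from Garibaldi's construction. Hence $G$ arises from it after a separable extension of odd degree.
\end{cor}

\begin{proof}
Write $E_8(\phi)=G(c;b)$; we may assume that $c$ is not a square. The subsystems of type $D_8$ form a single $W$-orbit, so we may identify the subgroup $H$ of \ref{D8} with $\hspin_{16}$. Let $\eta\in H^1(k,H)$ be the image of $(c,t(b))$.

Write $\psi(c;b)$ as the product of the norm forms of two quaternion algebras $Q_1,Q_2$, and let $\eta'\in H^1(k,H)$ be the image of $(Q_1,Q_1,Q_2,Q_2,1)$. The algebra with involution attached to $\eta'$ is the tensor product of these four algebras with their canonical involutions. Its involution is adjoint to $\psi(c;b)$ by \cite[11.1]{KMRT}. By Lemma \ref{D8.lem} and \cite[Lemma 4.1]{Ga}, the classes $\eta$ and $\eta'$ have the same image in $H^1(k,\PSO_{16})$. They therefore differ by some $\zeta\in H^1(k,\mu_2)$, and $\eta$ is the image of $(Q_1,Q_1,Q_2,Q_2,\zeta)$.
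\end{proof}

\begin{eg}[Tits's construction]
Suppose that $k$ has characteristic zero, and let $\gamma$ be a 3-Pfister factor of a 5-Pfister form $\phi$. Apply Tits's construction to the octonion algebra with norm $\gamma$ and the reduced Albert algebra with $f_3=e_3(\gamma)$ and $f_5=e_5(\phi)$. By \cite{GS}, the resulting group has Rost invariant zero and $u=e_5(\phi)$. It is split by any extension of degree $\le2$ that splits $\gamma$, so it is $E_8(\phi)$ by Th.~\ref{bij} and Cor.~\ref{symbol}. Thus, up to odd-degree extensions, the examples studied in \cite{GS} exhaust the groups whose Rost invariant has odd order.
\end{eg}

Finally, we determine all mod 2 and Witt invariants of these groups. Let $H^1(*,E_8)_0$ be the functor that assigns to an extension $F/k$ the set of groups of type $E_8$ over $F$ whose Rost invariant has odd order.

\begin{cor}
The invariants $H^1(*,E_8)_0\to H^\bullet(*,\Z/2\Z)$ form a free $H^\bullet(k,\Z/2\Z)$-module with basis $1$, $e_5(\phi_G)$. The invariants $H^1(*,E_8)_0\to W(*)$ form a free $W(k)$-module with basis $1$, $\phi_G$.
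\end{cor}

\begin{proof}
For both targets, restriction to an extension of odd degree is injective. So by Th.~\ref{main}, every invariant takes the same value on $G$ as on $E_8(\phi_G)$. The maps $\phi\mapsto E_8(\phi)$ and $G\mapsto\phi_G$ therefore identify the invariants of $H^1(*,E_8)_0$ with those of 5-Pfister forms. Serre showed that the latter are free with the stated bases \cite[Part 1, \S\S18, 27]{GMS}.
\end{proof}

\end{document}
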